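\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Generic dynamical spectra in arbitrary dimension]
{Continuity of Hausdorff dimension across generic Lagrange and Markov spectra of geodesic flows in arbitrary dimension}
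\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a basic set of the geodesic flow of a Riemannian manifold of any dimension, for instance the whole unit tangent bundle of a closed negatively curved manifold. Given a function $f$, let $D(t)$ be the largest Lyapunov dimension of an ergodic measure on $\Lambda$ carried by $\{f\le t\}$.

We prove that, for a generic metric and almost every $f$, the function $D$ is continuous and the parts of the Lagrange and Markov spectra below $t$ both have Hausdorff dimension $\min\{1,2D(t)\}$. They have zero Lebesgue measure if $D(t)<1/2$ and positive measure if $D(t)>1/2$. No conformality, bunching or bound on the dimension of $\Lambda$ is assumed. The proof also shows that, for a generic metric, the Hausdorff and box dimensions of $\Lambda$ are given by Falconer's singular value formula.
\end{abstract}

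\maketitle

\section{Introduction}

Moreira \cite{Mo} showed that the classical Lagrange and Markov spectra, cut at height $t$, have a common Hausdorff dimension which is continuous in $t$. Generic versions were obtained for thin horseshoes of area-preserving maps in \cite{CMM}, for thin horseshoes of geodesic flows of surfaces by Cerqueira, Moreira and Roma\~na \cite{CMR}, and for all conservative surface horseshoes in \cite{LMV}. These results use that the stable and unstable directions are lines, so that a horseshoe is a product of two regular Cantor sets in $C^1$ coordinates. The purpose of this paper is to treat geodesic flows in every dimension, where no such structure exists.

\subsection{Dynamical Markov and Lagrange spectra}

Let $N$ be a manifold of dimension $d+1\ge2$. We identify the unit tangent bundles of all metrics on $N$ with the bundle $SN$ of directions, and write $\phi=\phi_g$ for the geodesic flow of a metric $g$. A \emph{basic set} is a compact, transitive, locally maximal hyperbolic set which is not a closed orbit. The Markov and Lagrange spectra of a function $f:SN\to\R$ over a basic set $\Lambda$ are
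$$M_{g,\Lambda,f}=\Big\{\sup_{\tau\in\R}f(\phi^\tau v):v\in\Lambda\Big\},\qquad
L_{g,\Lambda,f}=\Big\{\limsup_{\tau\to+\infty}f(\phi^\tau v):v\in\Lambda\Big\}.$$

Let $\mu$ be an ergodic measure on $\Lambda$ with entropy $h$ and positive Lyapunov exponents $\lambda_1\le\dots\le\lambda_d$. Its (unstable) \emph{Lyapunov dimension} is
$$D(\mu)=\max\big\{s\in[0,d]:\ \lambda_1+\dots+\lambda_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\lambda_{\lfloor s\rfloor+1}\le h\big\}.$$
For a compact invariant set $X\subset\Lambda$, let $D(X)$ be the supremum of $D(\mu)$ over the ergodic measures on $X$, with $D(\emptyset)=0$. This is the zero of Falconer's singular value pressure on $X$. We put
$$\Lambda_t=\{v\in\Lambda: f(\phi^\tau v)\le t\text{ for all }\tau\in\R\},\qquad D(t)=D(\Lambda_t).$$
Throughout, $\dim$ is Hausdorff dimension and $\dim_B$ is box dimension.

\subsection{Statement of the main result}

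Fix $3\le r\le\infty$, a $C^r$ metric $g_0$ on $N$ and a basic set $\Lambda_0$ of $\phi_{g_0}$. Let $\cU$ be a small open neighborhood of $g_0$ in the compact-open $C^r$ topology, and let $\Lambda$ be the continuation of $\Lambda_0$ for $g\in\cU$.

\begin{theorem}\label{t.A}
There is a residual set $\cU^*\subset\cU$ such that each $g\in\cU^*$ admits a set $\cH_{g,\Lambda}\subset C^1(SN,\R)$ and a finite-dimensional space $\cP\subset C^{r-1}(SN,\R)$ with the following properties. For every $f_0\in C^1(SN,\R)$ we have $f_0+p\in\cH_{g,\Lambda}$ for Lebesgue almost every $p\in\cP$. For every $f\in\cH_{g,\Lambda}$:
\begin{itemize}
\item[(a)] the function $t\mapsto D(t)$ is continuous;
\item[(b)] for all $t\in\R$,
$$\dim(L_{g,\Lambda,f}\cap(-\infty,t))=\dim(M_{g,\Lambda,f}\cap(-\infty,t))=\min\{1,2D(t)\};$$
\item[(c)] the two sets in {\rm(b)} have zero Lebesgue measure if $D(t)<1/2$, and positive Lebesgue measure if $D(t)>1/2$;
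\item[(d)] $\dim\Lambda_t=\dim_B\Lambda_t=1+2D(t)$ whenever $\Lambda_t\ne\emptyset$.
\end{itemize}
\end{theorem}

In particular the good functions are dense in $C^j(SN,\R)$ for $1\le j\le r-1$. If $N$ is closed and $g_0$ is negatively curved, one may take $\Lambda=SN$. Since the statement is local in the metric, it then holds for a residual subset of all negatively curved metrics on $N$.

For $d\ge2$ the dimension of $\Lambda$ itself has to be determined along the way.

\begin{theorem}\label{t.B}
If $g\in\cU^*$, then every non-empty compact locally maximal invariant set $X\subset\Lambda$ satisfies $\dim X=\dim_BX=1+2D(X)$.
\end{theorem}

\begin{remark}
The formula in Theorem \ref{t.B} is modelled on Falconer's theorem for self-affine sets \cite{Fa}. For nonlinear non-conformal repellers, the upper bound is in \cite{FS1} and lower bounds by a different pressure are in \cite{CPZ}. Equality is known for special transversal families \cite{FS2} and, by recent work of Li, Pan, Tong and Xu \cite{LPTX}, for generic surface repellers. The dimension of higher-dimensional horseshoes can be discontinuous \cite{BDV}; see \cite{MS} for questions on the typical case. Here there is a further difficulty: a perturbation of the metric cannot be localized in phase space, because it affects every geodesic that crosses its support.
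\end{remark}

\begin{remark}
Item (c) is a measure-theoretic form of the phase transition found for surface maps in \cite{LM}. We make no claim about interior points of the spectra, or about functions which depend only on the footpoint.
\end{remark}

\section{Proof of the main result}

The upper bounds, which hold for every metric, are in \S\ref{ss.upper}. In \S\ref{ss.dom} we approximate measures by dominated horseshoes. In \S\S\ref{ss.U}--\ref{ss.random} we show that for generic metrics these horseshoes have the expected dimension. In \S\ref{ss.H} we show that for almost every $f$, orbits which are typical for a measure of positive entropy approach each level of $f$ only subexponentially fast. This replaces the combinatorial arguments of \cite{Mo,CMM}, which use the order of the real line, and lets us place the horseshoes strictly below a given level (\S\ref{ss.lower}).

\subsection{Reduction to Poincar\'e maps}

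We use Bowen's coding \cite{Bo}, \cite[Chapter 9]{PP}. It provides finitely many small disjoint smooth cross-sections $\Theta_i$, identified with balls of $\R^{2d}$, and local Poincar\'e maps $\cR_{ij}$ from $\Theta_i$ to $\Theta_j$ with small positive transit times. It also provides an irreducible subshift of finite type $(\Sigma,\sigma)$ and a continuous map $\pi:\Sigma\to\bigsqcup\Theta_i$ with
$$\pi(a)\in\Theta_{a_0},\qquad \pi(\sigma a)=\cR_{a_0a_1}(\pi(a))=\phi^{\tau(a)}(\pi(a)),$$
such that the induced map from the suspension of $\Sigma$ onto $\Lambda$ is bounded-to-one. We regard elements of $\Sigma$ as paths in a finite graph. As $\cU$ is small, the same sections and subshift serve for all $g\in\cU$; we write $\pi_g$ when the metric matters. By hyperbolicity there are $C>0$ and $\vartheta<1$ such that:
\begin{itemize}
\item[(H1)] two orbits of the same sequence of maps $\cR_{a_ia_{i+1}}$, $-q\le i<q$, are $C\vartheta^q$-close at time $0$;
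\item[(H2)] $|\pi_g-\pi_{g'}|\le C\|g-g'\|_{C^1}$, the norm being taken on a compact neighborhood of the projection of $\Lambda$ to $N$.
\end{itemize}

Let $A(a)$ be the derivative of $\cR_{a_0a_1}$ at $\pi(a)$, let $A^n$ be the associated cocycle, and let $E^s\oplus E^u$ be its hyperbolic splitting. The geodesic flow is symplectic, so the Lyapunov exponents come in pairs $\pm\lambda_i$. For $f\in C^1$ put
$$F(a)=\max_{0\le\tau\le\tau(a)}f(\phi^\tau\pi(a)).$$
On each cylinder $[a_0a_1]$, both $A$ and $F$ are Lipschitz functions of $\pi(a)$. So they oscillate by $O(\vartheta^q)$ on sequences which agree on $[-q,q]$. The spectra are the sets of values of $\sup_jF(\sigma^ja)$ and of $\limsup_{j\to+\infty}F(\sigma^ja)$, and
$$\Sigma_t:=\pi^{-1}(\Lambda_t)=\{a:F(\sigma^ja)\le t\text{ for all }j\}.$$

We define $D$ for measures and subshifts of $\Sigma$ by means of the cocycle $A$. Suspending a measure divides its entropy and its exponents by the same number, and finite-to-one factors preserve entropy. Hence $D(X)=D(\pi^{-1}X)$ for compact invariant $X\subset\Lambda$. Flow boxes show that the Hausdorff and upper box dimensions of a non-empty $X$ exceed those of $\pi(\pi^{-1}X)$ by one.

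Fix $K$ such that $e^K$ exceeds the number of symbols and the Lipschitz constants of the maps $\cR_{ij}$.

\begin{lemma}\label{l.balls}
For every $\gamma>0$ there is $C$ such that each ball of radius $e^{-Km}$ in a section meets the images of at most $Ce^{\gamma m}$ cylinders $[a_0\dots a_{m-1}]$.
\end{lemma}

\begin{proof}
Let $k_0$ bound the cardinality of the fibers of $\pi$. By compactness, for each $q$ there is $\delta>0$ such that any set of diameter at most $\delta$ meets the images of at most $k_0$ cylinders $[a_0\dots a_q]$. Consider a set of diameter $\delta e^{-Km}$. For $jq\le m$, its points with given symbols $a_0,\dots,a_{jq}$ are sent by one composition of Poincar\'e maps to a set of diameter at most $\delta$. So there are at most $k_0$ choices for the next $q$ symbols, and at most $k_0^{m/q+1}$ cylinders in all. Take $q$ large.
\end{proof}

\subsection{Upper semicontinuity and upper bounds}\label{ss.upper}

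\begin{proposition}\label{p.upper}
Let $g\in\cU$.
\begin{itemize}
\item[(i)] If subshifts $X_j\subset\Sigma$ decrease to $X$, then $D(X_j)\to D(X)$.
\item[(ii)] For each subshift $X$, the upper box dimension of $\pi(X)$ is at most $2D(X)$.
\end{itemize}
\end{proposition}

\begin{proof}
For an isomorphism $B$ between $d$-dimensional Euclidean spaces, let $\alpha_1\ge\dots\ge\alpha_d$ be the singular values of $B^{-1}$. Given $s>0$, put $k=\min\{\lceil s\rceil,d\}$ and $\alpha(B)=\alpha_k$. Set $\psi^s(B)=\alpha_1\cdots\alpha_{k-1}\alpha_k^{s-k+1}$ if $s\le d$, and $\psi^s(B)=|\det B|^{-s/d}$ if $s>d$. This function is submultiplicative. Therefore
$$P_s(\mu)=h(\mu)+\lim_{n\to\infty}\frac1n\int\log\psi^s(A^n|E^u)\,d\mu$$
is upper semicontinuous in $\mu$, and it is the average of its values on ergodic components. For ergodic $\mu$, we have $P_s(\mu)\ge0$ if and only if $s\le D(\mu)$; the case $s>d$ follows from Ruelle's inequality.

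(i) If $0<s<\inf_j D(X_j)$, take measures $\mu_j$ on $X_j$ with $P_s(\mu_j)\ge0$. A limit measure is carried by $X$ and has an ergodic component with $P_s\ge0$. So $D(X)\ge s$.

(ii) Let $s>D(X)$, so that the maximum of $P_s$ over measures on $X$ is negative. By the subadditive variational principle \cite{CFH}, this maximum is the exponential growth rate of
$$\Phi_n^+=\sum_{w}\max_{a\in X\cap[w]}\psi^s(A^n(a)|E^u),$$
where $w$ runs over the words of length $n$ of $X$. The analogous sums $\Phi_n^-$ for $A^{-n}|E^s$ also decay, by the symmetry of the exponents. Fix $n$ such that $A^n|E^s$ and $A^{-n}|E^u$ have norms at most $1/4$ and $C_0\Phi_n^\pm<1/2$. Here $C_0$ is a constant depending only on $d$, which appears below.

Let $\rho$ be small. For $a\in X$, let $m^+$ be the least $m$ with
$$\prod_{0\le i<m}\alpha(A^n(\sigma^{in}a)|E^u)\le\rho.$$
This product is then comparable to $\rho$. Define $m^-$ in the same way for the past. Group the points of $X$ according to $m^+$, $m^-$ and their word on $[-nm^--q,nm^++q]$, and choose a point $a$ in each group. At each $\pi(\sigma^{in}a)$ use centered coordinates $E^s\times E^u$. Given a small $\eta>0$, fix $q$ large, independently of $\rho$. By (H1) and a cut-off, the group then moves under globally defined maps $G_i$ whose derivatives are $\eta$-close to the block diagonal matrices $A^n(\sigma^{in}a)$.

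A \emph{tube of width $\rho'$} is the set of points at vertical distance at most $\rho'$ from the graph of a $\frac12$-Lipschitz map $E^s\to E^u$. Fix such a tube and let $B=A^n(\sigma^{in}a)|E^u$. The preimage of its graph under $G_i$ is the graph of a $\frac12$-Lipschitz map $\gamma$, by the usual graph transform. The vertical deviation of $G_i(z,\gamma(z)+e)$ from the original graph is $Be+O(\eta|e|)$. So this point lies in the tube only if $|Be|\le2\rho'$. These vectors $e$ form an ellipsoid, which is covered by $C_0\psi^s(B)\alpha(B)^{-s}$ balls of radius $\alpha(B)\rho'$. Translating $\gamma$ by their centers, we cover the preimage of the tube by the same number of tubes of width $\alpha(B)\rho'$.

At time $nm^+$ the group lies in one tube of width $1$. So at time $0$ it is covered by at most
$$C\rho^{-s}\prod_{0\le i<m^+}C_0\,\psi^s(A^n(\sigma^{in}a)|E^u)$$
tubes of width $\rho$. The past gives a similar cover by tubes around graphs over $E^u$. Two tubes of opposite types meet in a set of diameter $O(\rho)$. Summing over the groups, $\pi(X)$ is covered by at most
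$$C\rho^{-2s}\sum_{m^+,m^-}(C_0\Phi_n^+)^{m^+}(C_0\Phi_n^-)^{m^-}\le C'\rho^{-2s}$$
sets of diameter $O(\rho)$.
\end{proof}

\subsection{Dominated horseshoes}\label{ss.dom}

Consider numbers $0=\chi_0<\chi_1<\dots<\chi_k$, multiplicities $d_1+\dots+d_k=d$, and $\eps>0$ with $4\eps<\chi_{l+1}-\chi_l$ for $0\le l<k$. Put $S_l=d_1\chi_1+\dots+d_l\chi_l$. Write $\R^{2d}=U_0\oplus U_1\oplus\dots\oplus U_k$ with $\dim U_0=d$ and $\dim U_l=d_l$, and use the maximum of the Euclidean norms of the components. For $0\le l\le k$ let
$$V_l=U_{l+1}\oplus\dots\oplus U_k,\qquad \cC_l=\{v:\text{the $V_l$-component of $v$ has norm }|v|\}.$$
Thus $\cC_k=\{0\}$. An invertible matrix $B$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] for $0\le l<k$, $B\cC_l\subset\cC_l$ and $|Bv|\ge e^{\chi_{l+1}-\eps}|v|$ on $\cC_l$;
\item[(A2)] for $1\le l\le k$, $|Bv|\le e^{\chi_l+\eps}|v|$ whenever $Bv\notin\cC_l$;
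\item[(A3)] for $0\le l<k$, on each subspace of dimension $\dim V_l$ contained in $\cC_l$, the Jacobian of $B$ lies between $e^{S_k-S_l-d\eps}$ and $e^{S_k-S_l+d\eps}$, volumes being measured after projection to $V_l$.
\end{itemize}
A product of $n$ admissible matrices is admissible for the data $(n\chi_l,n\eps)$. If the factors are interior points of the admissible set, so is the product.

Let $\cW$ be a set of $e^H\ge2$ paths of the same length $n$ from a symbol $*$ to itself. We call them \emph{blocks}, and regard $\cW^\Z$ as a subset of $\Sigma$.

\begin{definition}\label{d.dom}
The set $\cW$ is \emph{$s$-dominated} for $g$ if the following holds both for the flow and for its inverse. There are linear coordinates on $\Theta_*$ and data $(\chi_l,d_l,\eps)$ such that $A^n(x)$ is in the interior of the admissible set for all $x\in\cW^\Z$, and
\begin{equation}\label{e.value}
\sum_{l=1}^k\frac{\min\{H,S_l\}-\min\{H,S_{l-1}\}}{\chi_l}-\frac{3d\eps}{\chi_1}>s.
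\end{equation}
\end{definition}

The sum in \eqref{e.value} is the Lyapunov dimension associated with entropy $H$ and exponents $\chi_l$. The next lemma is Katok's horseshoe construction \cite{KM}, with domination as in \cite{ACW,CPZ}. The level $\{F=t\}$ is treated as a singular set.

\begin{lemma}\label{l.loops}
Let $\mu$ be ergodic on $\Sigma$ and let $0<s<D(\mu)$. Suppose that $\mu$-almost surely $F<t$ and $|j|^{-1}\log(t-F(\sigma^ja))\to0$ as $|j|\to\infty$. Then, for arbitrarily large $n_0$, there is a set $\Gamma\subset\supp\mu$ of positive measure, whose points agree on $[-n_0,n_0]$, with the following properties. Call a path $a_0\dots a_n$ a \emph{loop} if $n>n_0$ and $a,\sigma^na\in\Gamma$.
\begin{itemize}
\item[(i)] Every bi-infinite concatenation $b$ of loops has $F(\sigma^jb)<t$ for all $j$.
\item[(ii)] For some $n$, the loops of length $n$ form an $s$-dominated set.
\end{itemize}
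\end{lemma}

\begin{proof}
Let $\lambda_1<\dots<\lambda_k$ be the distinct positive exponents of $\mu$. Let $\eps_0$ be small, with $\vartheta e^{2\eps_0}<1$. The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM} gives measurable matrices $Q(a)$ such that $|j|^{-1}\log\|Q(\sigma^ja)^{\pm1}\|\to0$ and $Q(\sigma a)^{-1}A(a)Q(a)$ is block diagonal. The block of an exponent $\lambda$ has all its singular values in $[e^{\lambda-\eps_0},e^{\lambda+\eps_0}]$. There is $\eta>0$ such that every matrix $\eta$-close to such a block diagonal matrix is in the interior of the admissible set for $(\lambda_l,2\eps_0)$. The same holds for the inverses, with stable and unstable blocks exchanged.

Choose $K_0$ and a set $\Gamma\subset\supp\mu$ of positive measure on which
$$\|Q(\sigma^ja)^{\pm1}\|\le K_0e^{\eps_0|j|},\qquad t-F(\sigma^ja)\ge K_0^{-1}e^{-\eps_0|j|}\qquad(j\in\Z).$$
Shrink $\Gamma$ so that $Q$ is very close to a constant matrix $Q_*$ on it. Then take $n_0$ large and intersect $\Gamma$ with a suitable cylinder on $[-n_0,n_0]$.

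Suppose that $b$ contains the loop $a_0\dots a_n$ in positions $0,\dots,n$. Then $b$ agrees with $a$ on $[-n_0,n+n_0]$. Let $0\le j<n$ and $j^*=\min\{j,n-j\}$. Using the bounds at both $a$ and $\sigma^na$, we get
$$F(\sigma^jb)\le t-K_0^{-1}e^{-\eps_0j^*}+C\vartheta^{n_0+j^*}<t,$$
$$\big\|Q(\sigma^{j+1}a)^{-1}\big(A(\sigma^jb)-A(\sigma^ja)\big)Q(\sigma^ja)\big\|\le CK_0^2e^{\eps_0(2j^*+1)}\vartheta^{n_0+j^*}<\eta/2.$$
The first inequality is (i). Replacing $Q(a)$ and $Q(\sigma^na)$ by $Q_*$ adds an error smaller than $\eta/2$ in the first and last steps. Hence $Q_*^{-1}A^n(b)Q_*$ is in the interior of the admissible set for $(n\lambda_l,2n\eps_0)$, and similarly for its inverse.

By ergodicity, $\mu(\Gamma\cap\sigma^{-n}\Gamma)\ge\mu(\Gamma)^2/2$ for infinitely many $n$. For large such $n$, the Shannon--McMillan--Breiman theorem gives at least $e^{n(h(\mu)-\eps_0)}$ loops of length $n$. The left side of \eqref{e.value} is then at least $D(\mu)-O(\eps_0)$.
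\end{proof}

\subsection{Description of $\cU^*$}\label{ss.U}

We write $\alpha\cdot\beta$ for the element of $\Sigma$ whose past $\alpha$ ends at $*$ and whose future $\beta$ starts at $*$. Given $\cW$, let $\nu^+$, $\nu^-$ and $\nu$ be the uniform Bernoulli measures on the spaces of futures, pasts and two-sided sequences made of blocks.

We say that $g$ has property $\Fr^+(\cW,s)$ if there are a Borel set $Y^+$ with $\nu^+(Y^+)>0$ and a constant $C$ such that, for every ball $B\subset\Theta_*$ of radius $\rho$,
\begin{equation}\label{e.Fr}
\nu^+\{\beta\in Y^+:\ \pi_g(\alpha\cdot\beta)\in B\text{ for some past }\alpha\}\le C\rho^s.
\end{equation}
Here $\alpha$ is \emph{any} past in $\Sigma$, not necessarily made of blocks. Property $\Fr^-(\cW,s)$, with a set $Y^-$ of pasts, is defined by exchanging past and future.

Let $\mathcal O^\pm(\cW,s)$ be the interior of the set of $g\in\cU$ with property $\Fr^\pm(\cW,s)$. We define
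$$\cU^*=\cU\setminus\bigcup_{\cW,\ s\in\mathbb Q,\ \pm}\partial\mathcal O^\pm(\cW,s).$$
Boundaries of open sets are closed and nowhere dense, so $\cU^*$ is residual.

\begin{proposition}\label{p.generic}
If $\cW$ is $s$-dominated for $g$, then $g$ lies in the closures of $\mathcal O^+(\cW,s)$ and $\mathcal O^-(\cW,s)$. In particular, if $g\in\cU^*$ and $s$ is rational, then $g$ has both properties $\Fr^\pm(\cW,s)$.
\end{proposition}

The flip $v\mapsto-v$ conjugates every geodesic flow to its inverse, so it suffices to treat the sign $+$. We follow the general strategy of Moreira and Yoccoz \cite{MY}: a random perturbation achieves a condition at one finite scale, and this condition is robust and propagates to all scales. The propagation is in the spirit of \cite{HS}.

Until the end of \S\ref{ss.random}, time is counted in blocks. For $x=(x_i)\in\cW^\Z$ we write $\bar\sigma=\sigma^n$ and $z_i^g(x)=\pi_g(\bar\sigma^ix)$, and we use the coordinates and data of Definition \ref{d.dom}. By compactness there is $\eta>0$ such that every matrix $\eta$-close to some $A^n(x)$, $x\in\cW^\Z$, is admissible. Put $\chi_{k+1}=2\chi_k$. For a large integer $T$ set
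$$T_1=C_1T,\qquad \rho_l=e^{-(\chi_l+\chi_{l+1})T_1/2}\quad(1\le l\le k),$$
where $C_1$ is a fixed integer larger than $(\chi_k+\eps+3)/\eps$.

\begin{lemma}\label{l.finite}
Let $\gamma>0$ and let $\cV$ be a neighborhood of $g$. For all large $T$ there are $g'\in\cV$ and a Borel set $\cG\subset\cW^\Z$ with $\nu(\cG)>1-\gamma$ such that the following holds. For $x\in\cG$ and $1\le l\le k$, the sequences $y\in\cG$ satisfying
$$y_i=x_i\ \ (i<0),\qquad |z_{-T_1}^{g'}(x)-z_{-T_1}^{g'}(y)|\le3\rho_l$$
have at most $\exp\big(T((H-S_l)^++2d\eps+\gamma)\big)$ distinct initial segments $y_0\dots y_{T-1}$.
\end{lemma}

We prove this lemma in \S\ref{ss.random}.

\begin{proof}[Proof of Proposition \ref{p.generic}]
By (H1), (H2) and the mean value formula, there are $q$ and a neighborhood $\cV$ of $g$ with the following property. If two elements of $\Sigma$ have the same blocks of $\cW$ at times $j-q,\dots,j+q$, then for any metric in $\cV$ the differences $v_j,v_{j+1}$ of their positions at times $j,j+1$ are related by an admissible matrix. We may take $\cV$ open and as small as we wish. Let $\gamma$ be small and $T$ large, and take $g'$ and $\cG$ from Lemma \ref{l.finite}. We show that every $g''$ close enough to $g'$ has property $\Fr^+(\cW,s)$.

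By the ergodic theorem for $\bar\sigma^T$ and Fubini's theorem, there are a past $\alpha_0$ made of blocks, a set $Y^+$ of positive measure and a constant $C$ such that
\begin{equation}\label{e.bad}
\#\{0\le i<I:\ \bar\sigma^{iT}(\alpha_0\cdot\beta)\notin\cG\}\le\gamma I+C\qquad(\beta\in Y^+,\ I\ge1).
\end{equation}
Let $B$ be a ball of small radius $\rho$, and let $Y_B$ be the set in \eqref{e.Fr} for $g''$. Put
$$m_l=\frac{\log(1/\rho)}{\chi_l+\eps}-C'\quad(1\le l\le k),\qquad m_{k+1}=0,$$
where $C'$ is a large constant independent of $\rho$.

Take $\beta,\beta'\in Y_B$ with the same first $m$ blocks, where $T_1+q\le m\le m_l$. Choose pasts $\alpha,\alpha'$ for which the corresponding points lie in $B$, and let $v_j$ be the difference of their positions at time $j$. We claim that $|v_{m-T_1}|\le\rho_l$.

If $l<k$ and $v_{m-T_1}\in\cC_l$, then (A1) applies up to time $m-q$. Hence
$$|v_{m-T_1}|\le Ce^{-(\chi_{l+1}-\eps)(T_1-q)}\le\rho_l$$
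because $T$ is large. If $v_{m-T_1}\notin\cC_l$, then none of $v_q,\dots,v_{m-T_1}$ lies in $\cC_l$. So (A2) gives
$$|v_{m-T_1}|\le C\rho\, e^{(\chi_l+\eps)m}\le\rho_l$$
by the choice of $C'$. In the remaining case $v_{m-T_1}=0$. This proves the claim.

Suppose also that $m$ exceeds a suitable constant $m_*$ and that $g''$ is close to $g'$. By (H1) and (H2), replacing $\alpha,\alpha'$ by $\alpha_0$ and $g''$ by $g'$ moves each of the two points at time $m-T_1$ by less than $\rho_k$. Therefore
\begin{equation}\label{e.close}
|z^{g'}_{m-T_1}(\alpha_0\cdot\beta)-z^{g'}_{m-T_1}(\alpha_0\cdot\beta')|\le3\rho_l.
\end{equation}

Let $I=\lfloor m_1/T\rfloor$. Split $Y_B$ into at most $2^I$ classes according to the set $J$ of indices counted in \eqref{e.bad}. Fix a class, and fix the first $iT$ blocks. Suppose that $i\notin J$, $iT\ge m_*$ and $m_{l+1}<iT\le m_l$. Then \eqref{e.close} and Lemma \ref{l.finite} leave at most $\exp(T((H-S_l)^++2d\eps+\gamma))$ choices for the next $T$ blocks. For the other indices we allow all $e^{HT}$ choices. Since $H-(H-S_l)^+=\min\{H,S_l\}$, we obtain
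$$\log\nu^+(Y_B)\le-\sum_{l=1}^k(m_l-m_{l+1})\min\{H,S_l\}+\Big(2d\eps+\gamma+\gamma H+\frac{\log2}{T}\Big)m_1+O(1).$$
The sum equals $\sum_lm_l(\min\{H,S_l\}-\min\{H,S_{l-1}\})$. Its $l$-th bracket is at most $d_l\chi_l$, so replacing $\chi_l+\eps$ by $\chi_l$ in the definition of $m_l$ changes the sum by at most $(d\eps/\chi_1)\log(1/\rho)$. By \eqref{e.value}, we get $\nu^+(Y_B)\le C\rho^s$ provided $\gamma$ was chosen small and $T$ large.
\end{proof}

\subsection{Random metrics: proof of Lemma \ref{l.finite}}\label{ss.random}

The use of independent random displacements to obtain singular value bounds comes from \cite{Fa,JPS}. The main task here is to find, for most pairs of geodesics, a displacement which acts on only one of them, and only once.

Fix an integer $r_0\ge5$ larger than the order of the derivatives needed to define a basic neighborhood of $g$ inside $\cV$. Let $\gamma',\kappa\in(0,1)$ be small constants, to be chosen at the end, and put
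$$\delta=e^{-\kappa T},\qquad \theta=\delta^{1/2},\qquad R=\delta^2.$$
Let $T'=T-\lceil3\kappa T/|\log\vartheta|\rceil$, so that $\vartheta^{T-T'}\le\delta^3$. Let $T_2=C_2T$, where $C_2>C_1$ is so large that $\vartheta^{T_2-T_1}=o(\rho_k)$. We call the block times $|i|\le T_2$ the \emph{window}. Geodesics and points $z_i(x)$ with no metric indicated refer to $g$.

\medskip\noindent\emph{Step 1: the random metric.}
Choose a maximal $\delta$-separated set of points $o$ in a compact neighborhood of the projection of $\Lambda$ to $N$. At each $o$ take centered coordinates $\xi_o$, obtained by an affine change from one of finitely many fixed charts, in which $g(o)$ is Euclidean. Let $\zeta\ge0$ be a smooth function equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. Let $q_i$ be the monomials of degree at most $2$. Define
$$g_\omega=e^{2u_\omega}g,\qquad u_\omega=\delta^{r_0}\sum_{o,i}\omega_{o,i}\,(\zeta q_i)(\xi_o/\delta),$$
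where the $\omega_{o,i}$ are independent and uniform in $[-1,1]$. The supports have bounded overlap, so $\|u_\omega\|_{C^j}=O(\delta^{r_0-j})$. Thus $g_\omega\in\cV$ for large $T$. By (H2), the orbits of $g_\omega$ are $O(\delta^4)$-close to those of $g$ with the same itinerary. We write $z_i^\omega$ for $z_i^{g_\omega}$, and $G_w^\omega$ for the Poincar\'e map of $g_\omega$ along a block $w$.

Suppose that the geodesic from $z_j(y)$ to $z_{j+1}(y)$ passes within $\delta$ of $o$, meets $B(o,6\delta)$ in a single short arc, and has its endpoints outside this ball. Fix all the variables except $\omega_o=(\omega_{o,i})_i$. We claim that, with $r_1=2dr_0+d$,
\begin{equation}\label{e.density}
\text{for }|z-z_j(y)|\le2R,\text{ the law of }G^\omega_{y_j}(z)\text{ has density at most }C\delta^{-r_1}.
\end{equation}

To see this, enlarge $B(o,6\delta)$ by the factor $1/\delta$. The rescaled metrics tend to the Euclidean one in $C^2$. The entrance of the geodesic of $z$ does not depend on $\omega_o$. Record its exit by its position and direction on a hyperplane which is orthogonal to the incoming line and lies beyond $B(0,3)$.

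Consider first the Euclidean metric and a line $\xi^0+te$ meeting $B(0,3/2)$. Under a conformal factor $e^{2u}$, the first variation $Z$ of the geodesic satisfies $Z''=\nabla^\perp u$. So the variation of the exit data is an invertible linear function of the pair $\int\nabla^\perp u\,dt$, $\int t\,\nabla^\perp u\,dt$. For $v,v'\perp e$, the function
$$u(\xi)=\zeta(\xi)\,\big\langle\xi-\xi^0,\ v+\langle\xi-\xi^0,e\rangle v'\big\rangle$$
is a combination of the $\zeta q_i$, and $\nabla^\perp u=\zeta\cdot(v+tv')$ on the line. The matrix with entries $\int\zeta\,t^{i+i'}dt$, $i,i'\in\{0,1\}$, is positive definite. Hence the first variation is onto, uniformly over these lines.

By continuity, for large $T$ we can select $2d$ of the variables $\omega_{o,i}$ in which the derivative of the exit map is $\delta^{r_0}(B+o(1))$, where $B$ is a fixed matrix with bounded inverse. In these variables the exit map is injective and has Jacobian at least $c\delta^{2dr_0}$. The passage from the rescaled exit data to the section $\Theta_*$ does not depend on $\omega_o$, and has Jacobian at least $c\delta^d$. This proves \eqref{e.density}.

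\medskip\noindent\emph{Step 2: resonances.}
Fix $\tau_0>0$ much smaller than the convexity radius near the projection of $\Lambda$, and such that every block lasts more than $3\tau_0$. Let $T_3=O(T)$ exceed the flow time of any $2T_2+2T$ consecutive blocks. An index $j\ge0$ is
\begin{itemize}
\item \emph{self-resonant} for $y$ if $z_j(y)$ is within $\theta$ of $\phi^\tau z_j(y)$ for some $\tau_0\le|\tau|\le T_3$, or within $\theta$ of $-\phi^\tau z_j(y)$ for some $|\tau|\le T_3$;
\item \emph{$x$-resonant} for $y$ if $z_j(y)$ is within $\theta$ of $\pm\phi^\tau z_0(x)$ for some $|\tau|\le T_3$.
\end{itemize}
We call $y$ \emph{simple} if it has at most $\gamma'T$ self-resonant indices in $[0,T')$. We claim that
\begin{equation}\label{e.simple}
\nu\{y\text{ is simple}\}\to1\qquad(T\to\infty).
\end{equation}

By stationarity and Markov's inequality, it suffices to show that $0$ is self-resonant with probability tending to zero. Let $i$ be the index of the block during which the close return takes place, and fix a large $i_0$.

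As $\theta\to0$, the event of a close return with $|i|<i_0$ decreases to a subset of the event that $z_0(y)$ is periodic or that $\phi^\tau z_0(y)=-z_0(y)$ for some $\tau$. The first possibility concerns countably many $y$. The second cannot occur, since $\phi^{\tau/2}z_0(y)$ would equal its own opposite.

For $|i|\ge i_0$, let $m=\lfloor c\min\{|i|,\kappa T\}\rfloor$ with $c>0$ small, and condition on the blocks outside $[0,m)$. By (H1), the $i$-th piece of the orbit is then known up to $O(\vartheta^{|i|/2})$. Since $\Theta_*$ is transverse to the flow, a close return forces $z_0(y)$ into one of boundedly many balls of radius $O(\theta+\vartheta^{|i|/2})=O(e^{-Knm})$. By Lemma \ref{l.balls}, this has conditional probability at most $Ce^{-Hm/2}$. Summing over $i_0\le|i|\le O(T)$ gives $O(e^{-c'i_0})+o(1)$ for some $c'>0$. This proves \eqref{e.simple}.

Now fix $x$. Let $\mathcal B(x)$ be the set of words $\bw\in\cW^T$ which are initial segments of simple sequences with the same past as $x$. Choose one such sequence $y^\bw$ for each $\bw$. Let $j(\bw)$ be the first index in $[0,T')$ which is neither self-resonant nor $x$-resonant for $y^\bw$, and put $j(\bw)=T'$ if there is none. Then, uniformly in $x$ and $j$,
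\begin{equation}\label{e.count}
\#\{\bw\in\mathcal B(x):j(\bw)=j\}\le e^{H(T-j)+O(\gamma'T)}.
\end{equation}

Indeed, let $m=\lfloor\kappa T/(2Kn)\rfloor$ and read $y=y^\bw$ from index $0$ until $j$ is reached or passed. At an $x$-resonant index $i$, the point $z_i(y)$ lies in one of $O(T)$ balls of radius $O(e^{-Knm})$ which depend only on $x$. By Lemma \ref{l.balls} there are $O(Te^{\gamma'm})$ possibilities for $y_i\dots y_{i+m-1}$. We record these blocks and jump to $i+m$. Any other index before $j$ is self-resonant; there we record one block and advance by one. There are at most $\gamma'T$ single steps. There are at most $T/m+1=O(1)$ jumps, so their positions can be chosen in polynomially many ways. The remaining blocks contribute at most $e^{H(T-j)}$. This gives \eqref{e.count}.

\medskip\noindent\emph{Step 3: a ball visited only once.}
Fix $\bw\in\mathcal B(x)$ with $j=j(\bw)<T'$. Write $y=y^\bw$ and $z_i=z_i(y)$. Let $\Delta$ be the geodesic arc in $N$ traced by $\phi^\tau z_j$ for $\tau_0\le\tau\le2\tau_0$. Take the geodesic of $x$ in the window, together with the geodesic of $y$ in the window minus the part $0\le\tau\le3\tau_0$. Cut them into $O(T)$ arcs of length at most $\tau_0$.

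Since $j$ is not resonant, no tangent vector of these arcs is within $c\theta$ of a tangent vector of $\Delta$ or of its opposite. Suppose that two points of $\Delta$ at distance $\ell$ from each other are both within $10\delta$ of one of these arcs. A short geodesic is determined by two of its points, so the tangent vectors agree up to sign with error $O(\delta/\ell)$. Hence $\ell=O(\delta/\theta)$.

The points of $\Delta$ within $10\delta$ of the other arcs therefore have total length $O(T\delta^{1/2})<\tau_0$. Choose a point of $\Delta$ outside this set, and a net point $o$ within $\delta$ of it. In the window, the geodesic of $x$ avoids $B(o,9\delta)$, and the geodesic of $y$ crosses this ball only once, during block $j$. In particular \eqref{e.density} applies.

\medskip\noindent\emph{Step 4: the probability of a close approach.}
For $\bw\in\mathcal B(x)$, let $\mathcal E_l(x,\bw)$ be the event that some $y'\in\cW^\Z$, with the past of $x$ and initial segment $\bw$, satisfies $|z^\omega_{-T_1}(x)-z^\omega_{-T_1}(y')|\le3\rho_l$. We prove that
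\begin{equation}\label{e.prob}
\mathbb P(\mathcal E_l(x,\bw))\le C\delta^{-r_1}e^{-S_l(T'-j)+2d\eps T},\qquad j=j(\bw).
\end{equation}
This is trivial if $j=T'$. Otherwise take $o$ from Step 3 and condition on all variables except $\omega_o$.

In the window, the perturbed geodesic of $x$ avoids the support of the functions attached to $o$. It is thus also a geodesic of the metric with $\omega_o=0$. By (H1) and the choice of $T_2$, the point $z^\omega_{-T_1}(x)$ is within $\rho_l$ of a point $\bar z$ which does not depend on $\omega_o$.

For $-T_1\le i<T'$, consider $G^\omega_{y_i}$ on $B(z_i,4R)$. It is independent of $\omega_o$ unless $i=j$, and its derivative is $A^n(\bar\sigma^iy)+o(1)$. Cutting off the nonlinear part, we obtain diffeomorphisms $G_i$ of $\R^{2d}$ which agree with $G^\omega_{y_i}$ on $B(z_i,2R)$ and whose derivatives are $\eta$-close to $A^n(\bar\sigma^iy)$. Only $G_j$ depends on $\omega_o$. Both tangent vectors and differences of points evolve under the $G_i$ by admissible matrices.

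Let $W_{-T_1}=\bar z+V_l$ and $W_{i+1}=G_i(W_i)$. By (A1), each $W_i$ is a graph over the whole of $V_l$, with chords in $\cC_l$: the induced maps of $V_l$ are expanding local diffeomorphisms, hence bijections. Give $W_i$ the measure $\mathrm{vol}_l$ lifted from $V_l$. If $l=k$, then $W_i$ is a point and has mass one. Note that $W_j$ is independent of $\omega_o$. So is the set
$$O=\{z\in B(z_{j+1},2R):\ G_{T'-1}\circ\dots\circ G_{j+1}(z)\in B(z_{T'},2R)\}.$$
Slicing $O$ by planes parallel to $V_0$ and applying (A3) with $l=0$, we see that its Lebesgue measure is at most $Ce^{-(S_k-d\eps)(T'-j)}$. Put
$$Z_\omega=\{z\in W_j\cap B(z_j,2R):G_j(z)\in O\}.$$
By Fubini's theorem and \eqref{e.density},
\begin{equation}\label{e.mean}
\mathbb E\,\mathrm{vol}_l(Z_\omega)\le CR^{\dim V_l}\,\delta^{-r_1}e^{-(S_k-d\eps)(T'-j)}.
\end{equation}

Suppose now that $\mathcal E_l(x,\bw)$ occurs, and let $u_i=z_i^\omega(y')$. By (H1) and (H2), $|u_i-z_i|=O(\delta^3)\le R$ for $-T_1\le i\le T'$. So $(u_i)$ is an orbit of the $G_i$, and $|u_{-T_1}-\bar z|\le4\rho_l$. Given $v\in V_l$ with $|v|\le R$, let $u_i'\in W_i$ be the orbit for which $u'_{T'}-u_{T'}$ has $V_l$-component $v$. Put $v_i=u_i'-u_i$.

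If $v_i\notin\cC_l$, then the earlier differences are not in $\cC_l$ either. In particular $|v_{-T_1}|\le4\rho_l$, because $u'_{-T_1}\in\bar z+V_l$. By (A2) and the choice of $C_1$,
$$|v_i|\le4\rho_le^{(\chi_l+\eps)(T_1+T)}\le4e^{-\eps T_1+(\chi_k+\eps)T}\le R.$$
If $v_i\in\cC_l$, then the later differences stay in $\cC_l$ and do not decrease, so $|v_i|\le|v_{T'}|=|v|\le R$. In both cases $|u_i'-z_i|\le2R$, and hence $u_j'\in Z_\omega$. Letting $v$ vary and using (A3), we get
$$\mathrm{vol}_l(Z_\omega)\ge cR^{\dim V_l}e^{-(S_k-S_l+d\eps)(T'-j)}\qquad\text{on }\mathcal E_l(x,\bw).$$
Comparison with \eqref{e.mean} gives \eqref{e.prob}.

\medskip\noindent\emph{Step 5: conclusion.}
Let $N_l(x,\omega)$ be the number of $\bw\in\mathcal B(x)$ for which $\mathcal E_l(x,\bw)$ occurs. It is a Borel function, since simplicity is an open condition and the events are closed conditions. By \eqref{e.count} and \eqref{e.prob}, for every $x$,
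$$\mathbb E\,N_l(x,\cdot)\le\exp\big(T((H-S_l)^++2d\eps+O(\gamma'+\kappa))\big).$$
The implied constant depends only on the horseshoe and on $r_0$. Choose $\gamma'$ and $\kappa$ so that the last term is at most $\gamma/2$. By Fubini's theorem and Markov's inequality, there is $\omega$ such that
$$N_l(x,\omega)\le\exp\big(T((H-S_l)^++2d\eps+\gamma)\big)\qquad(1\le l\le k)$$
for all $x$ outside a set of measure at most $ke^{-\gamma T/2}$. Let $g'=g_\omega$, and let $\cG$ consist of the simple $x$ satisfying these bounds. By \eqref{e.simple}, the lemma follows. \qed

\subsection{Description of $\cH_{g,\Lambda}$}\label{ss.H}

Fix $g\in\cU$. For each $\cW$ and rational $s>0$ such that $g$ has both properties $\Fr^\pm(\cW,s)$, fix corresponding sets $Y^\pm$. Given a path $w$ from $*$ to $*$, let $\nu_w$ be the image of $\nu^-|_{Y^-}\times\nu^+|_{Y^+}$ under $(\alpha,\beta)\mapsto\alpha\cdot w\beta$. This is a countable family of non-zero measures on $\Sigma$. For each $j\in\Z$ and all balls $B$ of radius $\rho$,
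\begin{equation}\label{e.frost}
\nu_w\{a:\pi(\sigma^ja)\in B\}\le C\rho^{2s},
\end{equation}
where $C$ is independent of $B$. Indeed, after splitting into finitely many cylinders, the positions at time $j$ and at the two ends of $w$ are related by fixed bi-Lipschitz maps. So $\pi(\alpha\cdot w\beta)$ and $\pi(\alpha w\cdot\beta)$ are confined to balls of radius $O(\rho)$. Property $\Fr^-$ then restricts $\alpha$, and property $\Fr^+$ restricts $\beta$, each to a set of measure $O(\rho^s)$.

\begin{definition}
A function $f\in C^1(SN,\R)$ belongs to $\cH_{g,\Lambda}$ if:
\begin{itemize}
\item[(i)] for every ergodic $\mu$ on $\Sigma$ with positive entropy and every $t\in\R$, almost surely $F\neq t$ and $|j|^{-1}\log|F(\sigma^ja)-t|\to0$ as $|j|\to\infty$;
\item[(ii)] for each measure $\nu_w$ above and each $j$, the image under $F\circ\sigma^j$ of any Borel set of positive $\nu_w$-measure has dimension at least $\min\{1,2s\}$, and has positive Lebesgue measure if $2s>1$.
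\end{itemize}
\end{definition}

Each $\Theta_i$ is the base of a flow box containing all the segments $\{\phi^\tau\pi(a):0\le\tau\le\tau(a)\}$ with $a_0=i$. Extend the $2d$ coordinates of $\Theta_i$ so that they are constant along the flow in this box, and cut them off away from these segments. Let $\cP\subset C^{r-1}(SN,\R)$ be the span of all the resulting functions.

\begin{lemma}\label{l.H}
For every $f_0\in C^1(SN,\R)$ and almost every $p\in\cP$, we have $f_0+p\in\cH_{g,\Lambda}$.
\end{lemma}

\begin{proof}
Parametrize $p$ by its coefficients, restricted to a cube $\mathcal Q$, and write $F_p$ for the function associated with $f_0+p$. Changing the coefficients attached to $\Theta_i$ by a vector $v$ adds exactly $\langle v,\pi(a)\rangle$ to $F_p(a)$ when $a_0=i$. Hence
\begin{equation}\label{e.trans}
\mathrm{Leb}\{p\in\mathcal Q:|F_p(a)-F_p(b)|\le\rho\}\le\frac{C\rho}{|\pi(a)-\pi(b)|}\qquad(a_0=b_0).
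\end{equation}

Property (ii) follows from the standard proof of Marstrand's theorem \cite[Chapter 9]{Ma}, applied on each cylinder $\{a_j=i\}$. By \eqref{e.frost}, the image of $\nu_w$ under $\pi\circ\sigma^j$ has finite $s'$-energy for $s'<2s$. By \eqref{e.trans}, for almost every $p$ its image under $F_p\circ\sigma^j$ has finite $s'$-energy for all $s'<\min\{1,2s\}$, and is absolutely continuous if $2s>1$.

Property (i) concerns uncountably many measures. We compare them with countably many Markov measures, as in the universal projection theorems of \cite{BSS} (see also \cite{JR}). Let $\varpi$ be a stationary Markov measure of finite order on $\Sigma$ with positive rational transition probabilities. Let $h_0\in(0,K)$ be rational, and put
$$\Gamma_m=\{a:\varpi([a_0\dots a_{m-1}])\le e^{-h_0m}\}.$$
By Lemma \ref{l.balls}, the $\varpi$-measure of the points of $\Gamma_m$ projecting to a given ball of radius $e^{-Km}$ is at most $Ce^{-h_0m/2}$. Using \eqref{e.trans} for the pairs at distance more than $e^{-Km}$, we get
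$$\int_{\mathcal Q}(\varpi\times\varpi)\{(a,b)\in\Gamma_m^2:\ a_0=b_0,\ |F_p(a)-F_p(b)|\le4e^{-2Km}\}\,dp\le Ce^{-h_0m/2}.$$
By Borel--Cantelli, for almost every $p$ the integrand is at most $e^{-h_0m/4}$ for all large $m$. For such $p$ and $m$, and for all $t$ at once,
\begin{equation}\label{e.level}
\varpi\{a\in\Gamma_m:|F_p(a)-t|\le2e^{-2Km}\}\le Ce^{-h_0m/8}.
\end{equation}
Fix $p$ for which this holds for all the countably many pairs $(\varpi,h_0)$, and write $F=F_p$.

Let $\mu$ be ergodic with entropy $h>0$, let $t\in\R$, and let $\gamma>0$ be small. Take a rational $h_0\in(0,h)$ and put $\gamma'=h_0\gamma/100$. Approximating the conditional probabilities of $\mu$, choose $\varpi$, of some order $q$, such that
$$h\le-\int\log\varpi(a_q\mid a_0\dots a_{q-1})\,d\mu<h+\gamma'.$$
For $j>0$ let $m=\lfloor\gamma j\rfloor$. By the Birkhoff and Shannon--McMillan--Breiman theorems, for $\mu$-almost every $a$ and all large $j$, the cylinder $I=[a_0\dots a_{2j}]$ satisfies
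\begin{equation}\label{e.typ}
\sigma^jI\subset\Gamma_m,\qquad \mu(I)\le e^{4\gamma'j}\varpi(I).
\end{equation}
The oscillation of $F$ on $\sigma^jI$ is $O(\vartheta^j)$, which is less than $e^{-2Km}$ because $\gamma$ is small. So if $|F(\sigma^ja)-t|\le e^{-2Km}$, then $\sigma^jI$ is contained in the set in \eqref{e.level}. The cylinders with this property and with \eqref{e.typ} have total $\mu$-measure at most $Ce^{4\gamma'j-h_0\gamma j/8}$, which is summable in $j$. Hence, almost surely, $|F(\sigma^ja)-t|>e^{-2K\gamma j}$ for all large $j$.

Negative $j$ are handled in the same way with the cylinders $[a_{2j}\dots a_0]$. Letting $\gamma\to0$ gives the limit in (i), and Poincar\'e recurrence gives $\mu\{F=t\}=0$.
\end{proof}

\subsection{Lower semicontinuity}\label{ss.lower}

\begin{proposition}\label{p.lower}
Let $g\in\cU^*$ and $f\in\cH_{g,\Lambda}$, and let $s$ be rational with $0<s<D(t)$. Then:
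\begin{itemize}
\item[(i)] $\dim\pi(\Sigma_{t'})\ge2s$ for some $t'<t$;
\item[(ii)] $L_{g,\Lambda,f}\cap(-\infty,t)$ has dimension at least $\min\{1,2s\}$, and has positive Lebesgue measure if $2s>1$.
\end{itemize}
\end{proposition}

\begin{proof}
Take an ergodic $\mu$ on $\Sigma_t$ with $D(\mu)>s$. It has positive entropy. Let $t_1\le t$ be the maximum of $F$ on $\supp\mu$. Since $f\in\cH_{g,\Lambda}$, Lemma \ref{l.loops} applies at the level $t_1$. It gives a set $\Gamma$ and an $s$-dominated set $\cW$ of loops. By compactness, the maximum $t'$ of $F$ over all shifts of $\cW^\Z$ is smaller than $t_1$. By Proposition \ref{p.generic}, $g$ has both properties $\Fr^\pm(\cW,s)$. Now \eqref{e.frost} with $w\in\cW$ and the mass distribution principle give (i).

For (ii) we insert one high excursion, as in \cite{Mo,MoRo}. Let $c=(t_1-t')/4$. A typical point of $\Gamma$ has a dense forward orbit in $\supp\mu$ and returns to $\Gamma$ infinitely often. So there is a loop $w$, cut from a sequence $a$, with a position $j_0$ as far as we wish from both ends such that $F(\sigma^{j_0}a)>t_1-c$.

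Consider the sequences $y=\alpha\cdot w\beta$ with $\alpha,\beta$ made of blocks of $\cW$. They all satisfy $F(\sigma^{j_0}y)>t'+2c$. They also satisfy $F(\sigma^jy)<t'+c$ for $|j|>j_1$, where $j_1$ does not depend on $y$. Thus $m(y):=\sup_jF(\sigma^jy)$ is attained at some $|j|\le j_1$, and $m(y)<t_1\le t$ by Lemma \ref{l.loops}(i).

Moreover $m(y)\in L_{g,\Lambda,f}$. Indeed, concatenate for $i=1,2,\dots$ the paths formed by the last $i$ blocks of $\alpha$, the loop $w$, and the first $i$ blocks of $\beta$. The forward limit set of the resulting sequence consists of all the shifts of $y$ and of some shifts of points of $\cW^\Z$. So the upper limit of $F$ along it is $m(y)$.

For some $|j|\le j_1$, the set $\{y:m(y)=F(\sigma^jy)\}$ has positive $\nu_w$-measure. Its image under $F\circ\sigma^j$ is contained in $L_{g,\Lambda,f}\cap(-\infty,t)$. The second property in the definition of $\cH_{g,\Lambda}$ gives (ii).
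\end{proof}

\subsection{End of proof of Theorems \ref{t.A} and \ref{t.B}}

The set $\cU^*$ is residual, and $\cH_{g,\Lambda}$ has the required size by Lemma \ref{l.H}. Let $g\in\cU^*$ and $f\in\cH_{g,\Lambda}$.

The function $D$ is non-decreasing. It is right-continuous by Proposition \ref{p.upper}(i), since $\Sigma_t=\bigcap_{t'>t}\Sigma_{t'}$. Given a rational $s$ with $0<s<D(t)$, Propositions \ref{p.lower}(i) and \ref{p.upper}(ii) provide $t'<t$ with
$$2s\le\dim\pi(\Sigma_{t'})\le2D(t').$$
So $D$ is also left-continuous, which is (a). The same two propositions show that the Hausdorff and box dimensions of $\pi(\Sigma_t)$ equal $2D(t)$, which gives (d).

Passing to a limit of shifts along which $F$ tends to its upper limit, or to its supremum, we see that
$$L_{g,\Lambda,f}\cap(-\infty,t)\subset M_{g,\Lambda,f}\cap(-\infty,t)\subset F(\Sigma_t).$$
The last set is a finite union of Lipschitz images of subsets of $\pi(\Sigma_t)$. So its dimension is at most $\min\{1,2D(t)\}$, and it has zero measure if $D(t)<1/2$. Proposition \ref{p.lower}(ii) supplies the reverse inequality, and positive measure when $D(t)>1/2$. This proves (b) and (c), and hence Theorem \ref{t.A}.

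Finally, let $X\subset\Lambda$ be as in Theorem \ref{t.B}. Proposition \ref{p.upper}(ii) bounds its upper box dimension by $1+2D(X)$, and $\dim X\ge1$. Let $s$ be rational with $0<s<D(X)$, and take an ergodic $\mu$ on $\pi^{-1}(X)$ with $D(\mu)>s$. Apply Lemma \ref{l.loops} with $f=0$ and $t=1$. Each shift of a point of the resulting set $\cW^\Z$ agrees on $[-n_0,n_0]$ with a point of $\supp\mu$. For large $n_0$, the corresponding orbits therefore stay in an isolating neighborhood of $X$, and so belong to $X$. Proposition \ref{p.generic} and \eqref{e.frost} give $\dim X\ge1+2s$. Letting $s\to D(X)$ proves Theorem \ref{t.B}. \qed

\begin{thebibliography}{LPTX}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).

\bibitem[BSS]{BSS} B. B\'ar\'any, K. Simon and A. \'Spiewak, \emph{Universal projection theorems with applications to multifractal analysis and the dimension of every ergodic measure on self-conformal sets simultaneously}, arXiv:2412.03529.

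\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Discontinuity of the Hausdorff dimension of hyperbolic sets}, C. R. Acad. Sci. Paris 320 (1995).

\bibitem[Bo]{Bo} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).

\bibitem[CFH]{CFH} Y. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008).

\bibitem[CPZ]{CPZ} Y. Cao, Y. Pesin and Y. Zhao, \emph{Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure}, Geom. Funct. Anal. 29 (2019).

\bibitem[CMM]{CMM} A. Cerqueira, C. Matheus and C. G. Moreira, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra}, J. Mod. Dyn. 12 (2018).

\bibitem[CMR]{CMR} A. Cerqueira, C. G. Moreira and S. Roma\~na, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra II}, arXiv:1711.03851.

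\bibitem[Fa]{Fa} K. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988).

\bibitem[FS1]{FS1} D.-J. Feng and K. Simon, \emph{Dimension estimates for $C^1$ iterated function systems and repellers. Part I}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[FS2]{FS2} D.-J. Feng and K. Simon, \emph{Dimension estimates for $C^1$ iterated function systems and repellers. Part II}, arXiv:2106.14393.

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[JPS]{JPS} T. Jordan, M. Pollicott and K. Simon, \emph{Hausdorff dimension for randomly perturbed self affine attractors}, Comm. Math. Phys. 270 (2007).

\bibitem[JR]{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, arXiv:1908.00271.

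\bibitem[KM]{KM} A. Katok and L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[LPTX]{LPTX} J. Li, W. Pan, Y. Tong and D. Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem[LM]{LM} D. Lima and C. G. Moreira, \emph{Phase transitions on the Markov and Lagrange dynamical spectra}, arXiv:1801.04636.

\bibitem[LMV]{LMV} D. Lima, C. G. Moreira and C. Villamil, \emph{Continuity of fractal dimensions in conservative generic Markov and Lagrange dynamical spectra}, arXiv:2305.07819.

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[Mo]{Mo} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).

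\bibitem[MoRo]{MoRo} C. G. Moreira and S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem[MS]{MS} C. G. Moreira and W. Silva, \emph{On the geometry of horseshoes in higher dimensions}, arXiv:1210.2623.

\bibitem[MY]{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\end{thebibliography}

\end{document}
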